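\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Cdim}{Confdim}
\DeclareMathOperator{\arccosh}{arccosh}

\begin{document}

\title{On the sublinear rigidity of Bourdon buildings\\ and hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is proved that every sublinear bi-Lipschitz equivalence between two Bourdon buildings lies at sublinear distance from an isometry. The same holds, with quasi-isometries in place of isometries, for hyperbolic groups whose boundary is connected, has no local cut points, and has conformal dimension less than two.
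\end{abstract}

\section{Introduction}\label{sec_intro}

Sublinear bi-Lipschitz equivalences (SBEs) were introduced by Cornulier \cite{Cor11} in the study of asymptotic cones of Lie groups. They are defined like quasi-isometries, except that the additive constant is replaced by a sublinear function of the distance to a base point. Such maps still induce bi-Lipschitz homeomorphisms of asymptotic cones, but they identify many Lie groups that are not quasi-isometric. It is a basic problem to decide which rigidity theorems of large-scale geometry survive under this weaker relation.

The asymptotic cones of a hyperbolic group are trees, so here the information has to come from the boundary. Cornulier \cite{Cor19} began the classification of hyperbolic groups up to SBE by showing that an SBE induces a bi-H\"older homeomorphism of boundaries. Pallier \cite{Pal20a} proved that this homeomorphism is quasi-M\"obius up to a sublinear error, and classified the rank one symmetric spaces. In \cite{Pal20b}, he introduced a conformal dimension that is invariant under SBEs, and used it to distinguish certain Heintze groups and Fuchsian buildings.

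The Bourdon buildings $I_{k,q}$, $k\ge5$, $q\ge3$, are the standard test case. Their chambers are regular right-angled hyperbolic $k$-gons, and each edge lies in $q$ chambers. Bourdon \cite{Bou97} computed the conformal dimension of their boundaries:
\begin{equation}\label{eq_Q}
\Cdim(\partial I_{k,q})=1+\frac{\log(q-1)}{\arccosh\frac{k-2}{2}}.
\end{equation}
Bourdon and Pajot \cite{BP00} proved that their quasi-isometries are at bounded distance from isometries, and Xie \cite{Xie06} extended this to other Fuchsian buildings. For SBEs, the result of \cite{Pal20b} separates two Bourdon buildings when the numbers (\ref{eq_Q}) differ. These numbers can coincide, as they do for $I_{5,4}$ and $I_{9,10}$. Thus the work above leaves the following open.

\vspace{5pt}
\noindent\textbf{Question}: Is a finitely generated group that admits an SBE to a hyperbolic group $G$ quasi-isometric to $G$? In particular, are two Bourdon buildings related by an SBE necessarily isometric?
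\vspace{5pt}

We show that the answer to the second part is yes. We also answer the first part positively when $G$ is a uniform lattice of a Bourdon building, and when $\partial G$ is connected, has no local cut points, and has conformal dimension less than two. In both cases we prove more: every SBE is at sublinear distance from a quasi-isometry; see Theorem \ref{thm_main}. Apart from groups with topologically rigid boundary, such as those in \cite{KK00}, we know of no earlier example of a one-ended hyperbolic group with this property. For general hyperbolic groups, the first part remains open.

The proofs of quasi-isometric rigidity in \cite{BP00,Xie06} differentiate the boundary map along curves. Boundary maps of SBEs lack, in general, the absolute continuity that this requires \cite{Pal20b}. In the real hyperbolic spaces of dimensions two and three, they need not be quasisymmetric at all (Remark \ref{rmk_sharp}). We therefore cannot differentiate the boundary map, and we have to use a feature that these spaces do not share.

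That feature is the index one property from the recent proof by Yang \cite{Yan26} that the $p$-energy on the Sierpi\'nski carpet is unique. Building on Hino \cite{Hin13}, Yang shows by a blowup argument that any two functions of finite energy are infinitesimally proportional, which turns a comparability of energies into an identity. The decisive condition is that the order of smoothness exceeds half the dimension, and in one of his two cases it enters through H\"older's inequality for a sum of oscillations over cells. We use index one to show that the level sets of a function of finite energy break into small pieces. Counting the pieces gives a quantity that is invariant under \emph{all} homeomorphisms and still controls the oscillation of the function. As a result, homeomorphisms of finite energy, and in particular the boundary maps of SBEs, are automatically quasisymmetric.

\section{Statement of main results}\label{sec_statement}

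The letters $c,C$ denote positive constants whose values may vary from line to line. A curve is a continuous image of $[0,1]$, and a continuum is a compact connected set. Balls $B(z,r)$ are open, and $\overline B(z,r)=\{d(z,\cdot)\le r\}$. An \emph{$r$-net} is a maximal set of points at mutual distances at least $r$. A metric space is \emph{$D$-regular} if the $D$-dimensional Hausdorff measure of $B(z,r)$ is comparable to $r^D$ for all $r$ up to the diameter.

A homeomorphism $f$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,+\infty)$ such that $d(x,y)\le t\,d(x,z)$ implies $d(fx,fy)\le\eta(t)\,d(fx,fz)$. The \emph{gauge} of the boundary $\partial G$ of a hyperbolic group consists of the metrics quasisymmetric to a visual metric, and $\Cdim(\partial G)$ is the infimum of all $D$ for which the gauge contains a $D$-regular metric. We write $|x|$ for the distance from $x$ to the base point, and $(x|y)$ for the Gromov product.

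\begin{definition}\label{def_SBE}
A map $\Phi:M\to M'$ of pointed metric spaces is an \emph{SBE} if there are $\kappa\ge1$ and a non-decreasing function $\psi$ with $\psi(t)=o(t)$ as $t\to+\infty$, such that
$$\kappa^{-1}d(x,y)-\psi(|x|\vee|y|)\le d(\Phi x,\Phi y)\le\kappa\,d(x,y)+\psi(|x|\vee|y|)$$
for all $x,y\in M$, and $\dist(x',\Phi(M))\le\psi(|x'|)$ for all $x'\in M'$. Two maps $\Phi,\Phi'$ are \emph{at sublinear distance} if $d(\Phi x,\Phi'x)=o(|x|)$.
\end{definition}

We use three facts from \cite{Cor11,Cor19}. Every SBE has an inverse up to sublinear distance, which is an SBE. A finitely generated group that admits an SBE to a hyperbolic group is hyperbolic. An SBE $\Phi:G\to H$ of hyperbolic groups extends continuously to a homeomorphism $\partial\Phi:\partial G\to\partial H$, and SBEs at sublinear distance have the same extension.

Let $\mathfrak G$ be the class of hyperbolic groups whose boundary is non-empty, connected, and without local cut points. By the facts above, $\mathfrak G$ is invariant under SBEs.

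For $p>1$ and a continuous map $f$ from a compact metric space $Y$ to a metric space, let
$$\mathcal E_p(f,r):=\sup_V\sum_{v\in V}\bigl(\diam f(B(v,r))\bigr)^p,$$
where $V$ runs over the $r$-nets of $Y$. We say that $f$ has \emph{finite $p$-energy} if $\sup_{r>0}\mathcal E_p(f,r)<+\infty$. The next proposition reduces our problem to one about such maps.

\begin{proposition}\label{prop_bdy}
Let $G,H\in\mathfrak G$, let $\Phi:G\to H$ be an SBE, and let $f=\partial\Phi$.
\begin{enumerate}[label=(\alph*)]
\item Give $\partial G$ any metric in its gauge, and $\partial H$ a $D$-regular metric in its gauge. For any $p>D$, we have $\lim_{r\downarrow0}\mathcal E_p(f,r)=0$. In particular, $f$ has finite $p$-energy.
\item $\Cdim(\partial G)=\Cdim(\partial H)$.
\item If $f$ is quasisymmetric, then $\Phi$ is at sublinear distance from a quasi-isometry.
\end{enumerate}
\end{proposition}

The group
$$\Gamma_{k,q}:=\langle s_i,\ i\in\mathbb Z/k\mathbb Z\mid s_i^q=1,\ [s_i,s_{i+1}]=1\rangle$$
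acts simply transitively on the chambers of $I_{k,q}$. Its boundary is a Menger curve (see \cite{Bou97}), so $\Gamma_{k,q}\in\mathfrak G$. We can now state our main theorem.

\begin{theorem}\label{thm_main}
Suppose that one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $G\in\mathfrak G$ and $\Cdim(\partial G)<2$.
\item $G=\Gamma_{k,q}$ for some $k\ge5$ and $q\ge3$.
\end{enumerate}
Then every SBE from $G$ to a finitely generated group $H$ is at sublinear distance from a quasi-isometry. In particular, if such an SBE exists, then $H$ is quasi-isometric to $G$.
\end{theorem}

\begin{corollary}\label{cor_class}
\begin{enumerate}[label=(\alph*)]
\item Every SBE $I_{k,q}\to I_{k',q'}$ is at sublinear distance from an isometry. Such an SBE exists if and only if $(k,q)=(k',q')$.
\item Two compact hyperbolic $3$-manifolds with non-empty totally geodesic boundary have a common finite cover if and only if there is an SBE between their fundamental groups.
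\end{enumerate}
\end{corollary}

Further groups of conformal dimension less than two are supplied by the bounds for polygonal complexes in \cite{BK15} and for small cancellation groups in \cite[Theorem 1.1]{Mac16}.

\begin{remark}\label{rmk_sharp}
In (i), local cut points cannot be allowed, and the inequality must be strict. Let $h:\mathbb R\to\mathbb R$ be the continuous function equal to $x\log(1/x)$ on $[0,e^{-2}]$ and of slope $1$ elsewhere. In the upper half-space model of $\mathbb H^2$ or $\mathbb H^3$, apply $h$ to the first coordinate. The distance from $(z,t)$ to $(z',t')$ is $2\log\frac{|z-z'|+t+t'}{\sqrt{tt'}}+O(1)$, so this bijection changes distances in the ball of radius $n$ by $O(\log n)$. Hence it is an SBE. Its boundary map is not quasisymmetric, since $h(x)/|h(-x)|\to+\infty$ as $x\downarrow0$. So the first conclusion of Theorem \ref{thm_main} fails for closed hyperbolic surface and $3$-manifold groups.
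\end{remark}

Theorem \ref{thm_main} rests on a regularity theorem for homeomorphisms of metric spaces.

\begin{definition}\label{def_adm}
A compact metric space with more than one point is \emph{admissible of dimension $D$} if it is $D$-regular and, for some $\lambda\ge1$, the following hold.
\begin{enumerate}[leftmargin=3.5em]
\item[(LC)] Any two points $x,y$ are joined by a curve of diameter at most $\lambda d(x,y)$.
\item[(AC)] If $d(x,y)=d(x,z)=r$, then $y,z$ are joined by a curve in $\{r/\lambda\le d(x,\cdot)\le\lambda r\}$.
\end{enumerate}
\end{definition}

These conditions imply that any two points outside $B(x,r)$ are joined by a curve outside $B(x,r/\lambda)$: move both towards $x$ until they reach distance $r$, and apply (AC).

For $G\in\mathfrak G$, visual metrics on $\partial G$ satisfy (LC) and (AC) by \cite[proof of Corollary 1.2]{Mac10}. Both conditions pass to every metric $d'$ in the gauge. This is immediate for (LC). For (AC), if $d'(x,y)=d'(x,z)$, then $d(x,y)\asymp d(x,z)$. Move the farther point towards $x$ along a curve given by (LC) until the two $d$-distances agree, and apply (AC) for $d$. The resulting curve stays at $d$-distance comparable to $d(x,y)$ from $x$, hence at $d'$-distance comparable to $d'(x,y)$.

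A compact space $Y$ is \emph{approximately self-similar} if there is $L_0\ge1$ such that every rescaled ball $(B(y,r),d/r)$, $r\le\diam Y$, is $L_0$-bi-Lipschitz homeomorphic to an open subset of $Y$. Visual metrics on boundaries of hyperbolic groups have this property \cite[Proposition 3.3]{BK13}. Following \cite{CK13}, a Lipschitz function $\pi:Y\to\mathbb R$ is \emph{Lipschitz light} if there is $C$ with the following property: for every $r>0$, every finite sequence in $Y$ with steps at most $r$, whose image has diameter at most $r$, has diameter at most $Cr$.

\begin{theorem}\label{thm_reg}
Let $Y$ be admissible of dimension $Q>1$, and suppose that one of the following holds.
\begin{enumerate}[label=(\Alph*)]
\item $Q<2$.
\item $Y$ is geodesic and approximately self-similar, supports a $(1,Q)$-Poincar\'e inequality, and admits a Lipschitz light function $\pi:Y\to\mathbb R$.
\end{enumerate}
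Then there is $p>Q$, equal to $2$ in case (A), such that every homeomorphism of finite $p$-energy from $Y$ onto an admissible space of dimension at most $p$ is quasisymmetric.
\end{theorem}

\begin{corollary}\label{cor_carpet}
Let $d_h=\log8/\log3$. Every self-homeomorphism of the standard Sierpi\'nski carpet that is H\"older continuous with exponent $d_h/2$ is an isometry.
\end{corollary}

The exponent $d_h/2$ is the threshold that appears in \cite{Yan26}.

To prove Theorem \ref{thm_reg}, we consider the path components of sets of the form $\{|u-t|<s\}$, which we call slabs of height $s$, and we maximize $\sum s_i^p$ over disjoint families of slabs. For a cutoff function on the target, this sum is bounded by a volume comparison. For its pullback to $Y$, index one shows that every annulus that meets both of the sets being separated contributes a definite amount. Since slabs are topological objects, the two sums agree, so the number of such annuli is bounded. The slabs play the role that the holes of a planar set play in Schramm's transboundary modulus \cite{Sch95} and in the carpet modulus of Bonk and Merenkov \cite{BM13}. The last step, from bounds on annuli to quasisymmetry, follows the pattern of Heinonen and Koskela \cite{HK98}.

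Section \ref{sec_bdy} proves Proposition \ref{prop_bdy}, and Section \ref{sec_mono} collects two lemmas on monotone functions. Section \ref{sec_slab} derives the slab inequality (Theorem \ref{thm_slab}) from index one. Theorems \ref{thm_reg} and \ref{thm_main} are proved in Sections \ref{sec_reg} and \ref{sec_main}. The verification of (B) for buildings is postponed to Section \ref{sec_building}.

\section{Proof of Proposition \ref{prop_bdy}}\label{sec_bdy}

Composing with a left translation, we may assume that $\Phi(1)=1$. For $\xi\in\partial G$, fix a geodesic ray $(\xi_n)_{n\ge0}$ from $1$ to $\xi$. All error terms below are uniform in the boundary points. The following lemma is a form of the estimates of Pallier \cite{Pal20a}; we include a short proof.

\begin{lemma}\label{lem_gromov}
For $\xi,\zeta\in\partial G$ and $n\ge0$, the following hold.
\begin{enumerate}[label=(\arabic*)]
\item $(\Phi\xi_n|f\xi)\ge|\Phi\xi_n|-o(n)$.
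\item If $(\xi|\zeta)\ge n$, then $(f\xi|f\zeta)\ge|\Phi\xi_n|-o(n)$.
\item If $(\xi|\zeta)\le n$, then $(f\xi|f\zeta)\le|\Phi\xi_n|+o(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Definition \ref{def_SBE} gives $(\Phi\xi_m|\Phi\xi_{m+1})\ge m/\kappa-o(m)$. For small $\varepsilon>0$, any finite sequence in $H$ satisfies $e^{-\varepsilon(x_0|x_l)}\le C\sum_ie^{-\varepsilon(x_i|x_{i+1})}$. Summing along the ray, we get $(\Phi\xi_m|f\xi)\ge m/\kappa-o(m)$.

Let $N=\lceil4\kappa^2\rceil n$. For large $n$, both $(\Phi\xi_N|f\xi)$ and $(\Phi\zeta_N|f\zeta)$ are at least $3\kappa n$, while $|\Phi\xi_n|\le2\kappa n$. By hyperbolicity, it suffices to prove (1)--(3) with $\Phi\xi_N,\Phi\zeta_N$ in place of $f\xi,f\zeta$.

On a geodesic triangle with vertices $1,\xi_N,\zeta_N$, the map $\Phi$ is a $(\kappa,a)$-quasi-isometric embedding, where $a=\psi(2N)+1=o(n)$. Dividing both metrics by $a\ge1$ does not increase the hyperbolicity constants. So by the Morse lemma \cite[Theorem III.H.1.7]{BH99}, the image of any segment of a side lies within $O(a)$ of a geodesic joining the images of its endpoints. This gives (1), and also
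$$|\Phi\xi_m|\le|\Phi\xi_{m'}|+O(a)\qquad\text{for }m\le m'\le N.$$
Now let $m$ be the integer part of $N\wedge(\xi|\zeta)$. The point $\xi_m$ is within $O(1)$ of all three sides. Hence $\Phi\xi_m$ is within $O(a)$ of all three sides of a geodesic triangle with vertices $1,\Phi\xi_N,\Phi\zeta_N$. Thus $(\Phi\xi_N|\Phi\zeta_N)=|\Phi\xi_m|+O(a)$, and (2) and (3) follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_bdy}]
(a) The boundaries are connected. Hence any metric in the gauge is related to a visual metric by a bi-H\"older quasisymmetry with distortion function of the form $C(t^\alpha\vee t^{1/\alpha})$; see \cite[Chapter 11]{Hei01}.

Let $V$ be an $r$-net of $\partial G$ with $r$ small, and let $v\in V$. Let $n$ be the integer part of $\sup\{(v|z):d(v,z)\ge r/2\}$. Some point lies at distance exactly $r/2$ from $v$, so $n\asymp\log(1/r)$. If $d(v,y)<r$ and $d(v,z)\ge r/2$, then $(v|y)\ge n-C$ and $(v|z)\le n+1$. By Lemma \ref{lem_gromov},
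$$(fv|fy)\ge|\Phi v_n|-o(n),\qquad(fv|fz)\le|\Phi v_n|+o(n).$$
Let $t_v$ be the distance from $fv$ to the complement of $f(B(v,r/2))$. Since $|\Phi v_n|\ge n/\kappa-o(n)$, there is $\beta>0$ such that, uniformly in $v$,
$$\diam f(B(v,r))\le r^{-o(1)}t_v,\qquad\diam f(B(v,r))\le r^{\beta}.$$
The balls $B(fv,t_v)$ are disjoint, so $\sum_vt_v^D\le C$. Therefore $\mathcal E_p(f,r)\le Cr^{\beta(p-D)-o(1)}\to0$.

(b) We use a theorem of Keith--Kleiner and Carrasco Piaggio \cite{Car13}, in the form stated in \cite[Section 2]{BK15}. Let $Z$ be arcwise connected and approximately self-similar, let $V_n$ be a $2^{-n}$-net, and let $d_0>0$ be small. Then $\Cdim(Z)\le p$ provided that there are weights $\rho_n:V_n\to[0,+\infty)$ with $\sum_v\rho_n(v)^p\to0$ such that, for every curve of diameter at least $d_0$, the weights of the balls $B(v,2^{-n})$ meeting it add up to at least $1$.

Take $Z=\partial G$ with a visual metric, and give $\partial H$ a $D$-regular metric in its gauge. Curves of diameter at least $d_0$ have images of diameter at least some $c>0$. By (a), the weights $\rho_n(v)=c^{-1}\diam f(B(v,2^{-n}))$ have the required properties for every $p>D$. So $\Cdim(\partial G)\le\Cdim(\partial H)$, and an inverse of $\Phi$ gives the opposite inequality.

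(c) By \cite{Pau96}, there is a quasi-isometry $\Phi'$ with $\partial\Phi'=f$. Let $g\in G$ and $n=|g|$. Since $G$ is non-elementary, there are $\xi,\zeta\in\partial G$ with $d(g,\xi_n)=O(1)$ and $(\xi|\zeta)=n+O(1)$. By Lemma \ref{lem_gromov}, $\Phi g$ lies within $o(n)$ of the point at distance $(f\xi|f\zeta)$ from $1$ on a ray to $f\xi$. The same is true of $\Phi'g$, so $d(\Phi g,\Phi'g)=o(n)$.
\end{proof}

\section{Some results on monotone functions}\label{sec_mono}

Let $\Omega$ be an open subset of a compact metric space. A continuous function $u$ is \emph{monotone on $\Omega$} if, for every open set $O$ with $\overline O\subseteq\Omega$ and every $z\in O$, there are continua $C_+,C_-\subseteq\overline O$, each joining $z$ to $\partial O$, such that $u\ge u(z)$ on $C_+$ and $u\le u(z)$ on $C_-$.

This property is preserved by homeomorphisms. It is also preserved by uniform limits, since Hausdorff limits of continua are continua. By the boundary bumping lemma, it holds whenever all non-empty sets $\{u\ge t\}$ and $\{u\le t\}$ are connected and not contained in $\Omega$.

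\begin{lemma}\label{lem_mono}
Let $X$ be admissible, let $E,F\subseteq X$ be continua, and let $g_0:X\to[0,1]$ be continuous, with $g_0=0$ on $E$ and $g_0=1$ on $F$. Then there is a continuous $g:X\to[0,1]$, with $g=0$ on $E$ and $g=1$ on $F$, such that all sets $\{g\ge t\}$ and $\{g\le t\}$ are connected, and
\begin{equation}\label{eq_osc}
\osc_Kg\le\osc_Kg_0\qquad\text{for every continuum }K.
\end{equation}
\end{lemma}

\begin{proof}
Let $g_1(z)$ be the minimum of $\max_Cg_0$ over all continua $C$ that contain $z$ and meet $E$. Then $g_1\ge g_0$, $g_1=0$ on $E$, and $g_1=1$ on $F$. For $t\ge0$, the set $\{g_1\le t\}$ is the component of $\{g_0\le t\}$ containing $E$. If $z,z'$ lie in a continuum $K$, then
$$g_1(z')\le g_1(z)\vee\max_Kg_0\le g_1(z)+\osc_Kg_0.$$
So $g_1$ satisfies (\ref{eq_osc}), and it is continuous by (LC).

Next let $g(z)$ be the maximum of $\min_Cg_1$ over all continua $C$ that contain $z$ and meet $F$. In the same way, $g$ is continuous, has the right values on $E$ and $F$, and satisfies (\ref{eq_osc}). For $t\in(0,1]$, the set $\{g\ge t\}$ is a component of the complement of the connected set $\{g_1<t\}$. In a connected space, the complement of such a component is connected \cite[\S46.III]{Kur68}. Thus $\{g<t\}$ is connected. For $t\in[0,1)$, the set $\{g\le t\}=\bigcap_{s>t}\overline{\{g<s\}}$ is therefore a nested intersection of continua.
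\end{proof}

The second lemma is the classical oscillation estimate for monotone functions. Integrals are taken with respect to $Q$-dimensional Hausdorff measure, and ``almost every curve'' refers to $Q$-modulus.

\begin{lemma}\label{lem_osc}
Assume (B). There are $A,C>1$ with the following property. Let $u$ be monotone on an open set $\Omega\supseteq\overline B(x,A^2s)$, and let $\rho\ge0$ be a Borel function. Suppose that $|u(a)-u(b)|\le\int_\gamma\rho$ for almost every rectifiable curve $\gamma$ in $\Omega$ whose endpoints $a,b$ satisfy $d(a,b)\ge s$. Then
$$\Bigl(\osc_{B(x,s)}u\Bigr)^Q\le C\int_{B(x,A^2s)\setminus B(x,s)}\rho^Q.$$
\end{lemma}

\begin{proof}
Let $a,b\in B(x,s)$ satisfy $u(a)>u(b)$, and let $t=As$, where $A>8$. By monotonicity, there is a continuum $E$ crossing the annulus $\{t\le d(x,\cdot)\le2t\}$ on which $u\ge u(a)$, and a continuum $F$ crossing $\{3t\le d(x,\cdot)\le4t\}$ on which $u\le u(b)$. We take each inside its annulus. Both have diameter at least $t$, and $t\le\dist(E,F)\le6t$.

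The space $Y$ is Loewner by \cite[Theorem 5.7]{HK98}, so the curves joining $E$ to $F$ have modulus at least a constant $c_0>0$. By \cite[Lemma 3.14]{HK98}, those that meet $B(x,s)$ or leave $B(x,A^2s)$ have modulus at most $C(\log(A/4))^{1-Q}$. Fix $A$ so that this is at most $c_0/2$. The remaining curves have modulus at least $c_0/2$, and $\rho/(u(a)-u(b))$ has integral at least $1$ along almost all of them.
\end{proof}

\section{Index one and the slab inequality}\label{sec_slab}

Let $u$ be a continuous function on an admissible space $Z$. For $z\in Z$ and $s>0$, the \emph{slab} $U_u(z,s)$ of \emph{height} $s$ is the path component of $\{|u-u(z)|<s\}$ containing $z$. For $\Omega\subseteq Z$, let
$$\mathcal P_p(u;\Omega):=\sup\sum_is_i^p,$$
where the supremum is over finite families of pairwise disjoint slabs $U_u(z_i,s_i)\subseteq\Omega$, none equal to $Z$. This quantity is superadditive over disjoint sets $\Omega$. For any homeomorphism $f:Y\to X$,
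\begin{equation}\label{eq_inv}
\mathcal P_p(g\circ f;Y)=\mathcal P_p(g;X).
\end{equation}
We also write
$$\omega(y,r):=\osc_{B(y,r)}u,\qquad\sigma(y,r):=\sup\{s:U_u(z,s)\subseteq B(y,r)\text{ for some }z\},$$
with $\sup\emptyset=0$. The number $\sigma(y,r)$ is finite if $B(y,r)\ne Z$.

For the rest of this section, $Y$ is as in Theorem \ref{thm_reg}. Our aim is the following inequality.

\begin{theorem}[Slab inequality]\label{thm_slab}
There are $p>Q$, equal to $2$ in case (A), and $L,C\ge1$ with the following property. If $B(y,2Lr)\ne Y$, and $u\in C(Y)$ has finite $p$-energy and is monotone on $B(y,2Lr)$, then
$$\omega(y,r)^p\le C\,\mathcal P_p(u;B(y,2Lr)).$$
\end{theorem}

The constant $C$ does not depend on the energy of $u$. The theorem follows by iterating an estimate between two scales. For $L\ge1$, let $M_L$ be an upper bound, valid for all $r>0$, on the number of points at mutual distances at least $r$ in a ball of radius $Lr$.

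\begin{proposition}\label{prop_step}
There are $p>Q$, equal to $2$ in case (A), and $L,C\ge1$, $\theta\in(0,\frac12]$ with the following property. If $B(y,Lr)\ne Y$, $u\in C(Y)$ is monotone on $B(y,Lr)$, and $V$ is a $\theta r$-net, then
\begin{equation}\label{eq_step}
\omega(y,r)^p\le C\sigma(y,Lr)^p+\frac1{2M_L}\sum_{v\in V\cap B(y,Lr)}\omega(v,\theta r)^p.
\end{equation}
\end{proposition}

In case (A), this comes from a direct count. It expresses that the pair $(u,d(y,\cdot))$ cannot cover a planar region of definite area unless the energy grows.

\begin{proof}[Proof of Proposition \ref{prop_step} in case (A)]
Let $L=5\lambda$, $W=V\cap B(y,Lr)$, and $s>\sigma(y,Lr)$. Take $a,b\in B(y,r)$ and a number $t$ between $u(a)$ and $u(b)$. By (LC), there is $z\in B(y,3\lambda r)$ with $u(z)=t$. The slab $U_u(z,s)$ is not contained in $B(y,Lr)$. So there is a curve $\gamma\subseteq\overline B(y,4\lambda r)$, from $z$ to a point at distance $4\lambda r$ from $y$, on which $|u-t|<s$.

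The function $d(y,\cdot)$ maps $\gamma$ onto an interval of length at least $r$, and maps each ball $B(v,\theta r)$ into an interval of length $2\theta r$. Hence $\gamma$ meets at least $1/(2\theta)$ of the balls $B(v,\theta r)$, $v\in W$. For each of them, $|t-u(v)|\le s+\omega(v,\theta r)$. Therefore
$$\frac1{2\theta}\le\#\{v\in W:|t-u(v)|\le s+\omega(v,\theta r)\}.$$
Integrating in $t$, and taking the supremum over $a,b$, we obtain
$$\omega(y,r)\le4\theta\sum_{v\in W}\bigl(s+\omega(v,\theta r)\bigr).$$
Since $\#W\le C\theta^{-Q}$, the Cauchy--Schwarz inequality gives
$$\omega(y,r)^2\le C\theta^{2-2Q}s^2+C\theta^{2-Q}\sum_{v\in W}\omega(v,\theta r)^2.$$
As $Q<2$, we can fix $\theta$ with $C\theta^{2-Q}\le1/(2M_L)$. Now let $s\downarrow\sigma(y,Lr)$.
\end{proof}

In case (B), the dimension may be large and this count fails. We combine index one, in its infinitesimal form, with a blowup argument. Write $\Lip u(x)=\limsup_{x'\to x}|u(x')-u(x)|/d(x,x')$.

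\begin{lemma}[Index one]\label{lem_index}
Assume (B), and let $u\in C(Y)$. For almost every $x$ with $0<\Lip u(x)<+\infty$, there is $c>0$ such that, for all small $t$, every curve from $x$ that leaves $B(x,t)$ contains a point $x'\in\overline B(x,t)$ with $|u(x')-u(x)|\ge ct$.
\end{lemma}

\begin{proof}
Since $\pi$ is Lipschitz light, every curve $\gamma$ satisfies
\begin{equation}\label{eq_light}
\diam\gamma\le C\diam\pi(\gamma).
\end{equation}
In particular, $\Lip\pi>0$ everywhere.

We use three results. By Cheeger \cite{Che99}, $Y$ is covered up to a null set by charts in which Lipschitz functions are differentiable almost everywhere. By David \cite{Dav21}, the dimension of a chart of positive measure is at most the Lipschitz dimension, that is, the least $n$ for which there is a Lipschitz light map to $\mathbb R^n$. So the charts have dimension one. By the Stepanov theorem of \cite{BRZ04}, $u$ is differentiable at almost every point where $\Lip u$ is finite.

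Thus, at almost every $x$ as in the statement, $u$ and $\pi$ have non-zero differentials in a one-dimensional chart. So for some $b\ne0$,
$$u(x')-u(x)=b\,(\pi(x')-\pi(x))+o(d(x,x'))\qquad\text{as }x'\to x.$$
Stop the given curve when it first reaches distance $t$ from $x$. By (\ref{eq_light}), the stopped curve contains a point $x'$ with $|\pi(x')-\pi(x)|\ge t/(2C)$. Take $c=|b|/(4C)$.
\end{proof}

\begin{lemma}\label{lem_blowup}
Assume (B), and let $L=80L_0^2$. For any $\Lambda>0$, there is $\theta\in(0,\frac12]$ with the following property. If $B(y,Lr)\ne Y$, $u\in C(Y)$ is monotone on $B(y,Lr)$, $V$ is a $\theta r$-net, and
$$\omega(y,r)=1,\qquad\sum_{v\in V\cap B(y,Lr)}\omega(v,\theta r)^Q\le\Lambda,$$
then $\sigma(y,Lr)\ge\theta$.
\end{lemma}

\begin{proof}
Suppose that, for each $j\ge2$, there is a counterexample $(u_j,y_j,r_j,V_j)$ with $\theta=1/j$. Let $h_j=r_j/j$ and
$$\rho_j:=\frac1{h_j}\sum_{v\in V_j\cap B(y_j,Lr_j)}\Bigl(\osc_{B(v,h_j)}u_j\Bigr)1_{B(v,2h_j)}.$$
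By regularity and bounded overlap, $\int\rho_j^Q\le C\Lambda$. Let $\gamma\subseteq B(y_j,Lr_j/2)$ be a rectifiable curve of diameter at least $4h_j$. If $\gamma$ meets $B(v,h_j)$, then it has length at least $h_j$ inside $B(v,2h_j)$. Hence $\osc_\gamma u_j\le\int_\gamma\rho_j$.

\emph{Step 1: rescaling.} Let $\phi_j$ be an $L_0$-bi-Lipschitz map from the ball $B(y_j,Lr_j/2)$, with its metric divided by $Lr_j/2$, onto an open subset of $Y$. Let $z_j=\phi_j(y_j)$ and $R=1/(10L_0)$. The set $\phi_j(B(y_j,Lr_j/4))$ is open, and its boundary is at distance at least $5R$ from $z_j$. As $Y$ is geodesic, this set contains $B(z_j,5R)$. Moreover, $\phi_j(B(y_j,r_j))\subseteq B(z_j,R/4)$.

Pass to a subsequence with $z_j\to z$. Replace $u_j$ by $u_j\circ\phi_j^{-1}$ minus its value at $z$, and $\rho_j$ by $\frac12L_0Lr_j\,\rho_j\circ\phi_j^{-1}$. For large $j$, these functions are defined on $\Omega=B(z,4R)$ and satisfy:
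\begin{enumerate}[label=(\arabic*)]
\item $u_j$ is monotone on $\Omega$, $u_j(z)=0$, and $\osc_{B(z,R/2)}u_j\ge1$;
\item $\int_\Omega\rho_j^Q\le C\Lambda$, and $\osc_\gamma u_j\le\int_\gamma\rho_j$ for every rectifiable curve $\gamma\subseteq\Omega$ of diameter at least $1/j$;
\item every $x\in B(z,R)$ is joined to the complement of $B(z,2R)$ by a curve in $\overline B(z,2R)$ on which $|u_j-u_j(x)|<1/j$.
\end{enumerate}
Here (3) holds because no slab of height $1/j$ was contained in $B(y_j,Lr_j)$.

\emph{Step 2: passing to the limit.} For $x\in\overline B(z,2R)$, apply Lemma \ref{lem_osc} with $s=RA^{-2i}$, $i=1,\ldots,N$. The annuli are disjoint, so
$$\Bigl(\osc_{B(x,RA^{-2N})}u_j\Bigr)^Q\le\frac{C\Lambda}{N}\qquad\text{whenever }\frac1j\le RA^{-2N}.$$
Thus $\{u_j\}$ is equicontinuous on the connected set $\overline B(z,2R)$. Along a subsequence, $u_j\to u$ uniformly there, and $\rho_j\to\rho$ weakly in $L^Q(\Omega)$. The limit $u$ is monotone on $B(z,2R)$ and non-constant on $B(z,R)$. By (2) and the lemmas of Mazur and Fuglede (see \cite{HKST15}), $\rho$ is a $Q$-weak upper gradient of $u$ in $B(z,2R)$. Lemma \ref{lem_osc} and Lebesgue differentiation now show that $\Lip u<+\infty$ almost everywhere in $B(z,R)$.

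Suppose that $\Lip u=0$ almost everywhere in $B(z,R)$. On almost every curve, $u$ is absolutely continuous and the exceptional null set has length zero. So $0$ is a weak upper gradient of $u$ in $B(z,R)$. By the Poincar\'e inequality, $u$ is constant on this connected set, which is false. Hence $0<\Lip u<+\infty$ on a subset of $B(z,R)$ of positive measure.

\emph{Step 3: contradiction.} Extend $u$ continuously to $Y$. Choose $x\in B(z,R)$, $c>0$, and $t<R$ as in Lemma \ref{lem_index}. The curve in (3) leaves $B(x,t)$, and therefore
$$ct\le\frac1j+2\sup_{\overline B(z,2R)}|u_j-u|.$$
The right-hand side tends to $0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_step} in case (B)]
Apply Lemma \ref{lem_blowup} with $\Lambda=4M_L$. The set $W=V\cap B(y,Lr)$ has at most $N=M_{L/\theta}$ points. Fix $p>Q$ with $N^{p/Q-1}\le2$. By homogeneity, either $\omega(y,r)\le\sigma(y,Lr)/\theta$, or $\omega(y,r)^Q\le\Lambda^{-1}\sum_{v\in W}\omega(v,\theta r)^Q$. In the second case, H\"older's inequality gives
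$$\omega(y,r)^p\le\Lambda^{-p/Q}N^{p/Q-1}\sum_{v\in W}\omega(v,\theta r)^p\le\frac1{2M_L}\sum_{v\in W}\omega(v,\theta r)^p.$$
So (\ref{eq_step}) holds in both cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_slab}]
Let $r_n=\theta^nr$, and let $V_n$ be an $r_n$-net. Define
$$W_0:=\{y\},\qquad W_{n+1}:=V_{n+1}\cap\bigcup_{v\in W_n}B(v,Lr_n).$$
Since $\theta\le\frac12$, all balls $B(v,Lr_n)$ with $v\in W_n$ lie in $B(y,2Lr)$. Let
$$a_n:=\sum_{v\in W_n}\omega(v,r_n)^p,\qquad b_n:=\sum_{v\in W_n}\sigma(v,Lr_n)^p.$$
Each point lies in at most $M_L$ of the balls $B(v,Lr_n)$, $v\in W_n$. Summing (\ref{eq_step}) over $W_n$, we get $a_n\le Cb_n+\frac12a_{n+1}$.

These balls can be divided into at most $M_{2L}$ families, each consisting of disjoint balls. Slabs contained in disjoint balls are disjoint, so $b_n\le M_{2L}\,\mathcal P_p(u;B(y,2Lr))$. Hence, with $C$ independent of $n$,
$$\omega(y,r)^p=a_0\le C\,\mathcal P_p(u;B(y,2Lr))+2^{-n}a_n.$$
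For $n\ge1$, we have $a_n\le\mathcal E_p(u,r_n)$, which is bounded. Let $n\to+\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm_reg}}\label{sec_reg}

Let $p,L$ be as in Theorem \ref{thm_slab}. Let $X$ be admissible of dimension $D\le p$, and let $f:Y\to X$ be a homeomorphism of finite $p$-energy. Take $\lambda$ to be a common constant for $X$ and $Y$ in Definition \ref{def_adm}.

\begin{proposition}\label{prop_sep}
There is $\delta>0$ with the following property. If $E,F\subseteq Y$ are continua with $f(E)\subseteq\overline B(x,R)$ and $f(F)\cap B(x,2R)=\emptyset$ for some $x\in X$ and $R>0$, then
$$\dist(E,F)\ge\delta\,(\diam E\wedge\diam F).$$
\end{proposition}

\begin{proof}
Let $g_0=(d(x,\cdot)/R-1)_+\wedge1$, and let $g$ be given by Lemma \ref{lem_mono} for $f(E)$ and $f(F)$. By (\ref{eq_osc}) and (LC), $g$ is Lipschitz, so $u=g\circ f$ has finite $p$-energy. We estimate the two sides of (\ref{eq_inv}).

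\emph{Upper bound.} Let $U_g(z_i,s_i)$ be disjoint slabs, none equal to $X$, so that $s_i\le1$. By (\ref{eq_osc}), $U_g(z_i,s_i)\supseteq U_{g_0}(z_i,s_i/2)$. If $z_i\notin\overline B(x,2R)$, follow a curve from $z_i$ to $x$ until it first meets $\overline B(x,2R)$. Since $g_0=1$ along the way, we obtain in all cases a point $z_i'\in\overline B(x,2R)$ with $U_{g_0}(z_i,s_i/2)=U_{g_0}(z_i',s_i/2)$.

By (LC), this slab contains $B(z_i',s_iR/(2\lambda))$. These balls are disjoint and lie in $B(x,3R)$, and $2R\le\diam X$. By regularity, $\sum_is_i^p\le\sum_is_i^D\le C$. Thus
\begin{equation}\label{eq_upper}
\mathcal P_p(u;Y)=\mathcal P_p(g;X)\le C,
\end{equation}
where $C$ depends only on $X$.

\emph{Lower bound.} Let $m=\diam E\wedge\diam F$ and $\varepsilon=\dist(E,F)$. Choose $y_0\in E$ with $\dist(y_0,F)=\varepsilon$. For $\varepsilon\le t\le m/(4\lambda)$, let
$$\Omega_t:=\{t/(2\lambda)<d(y_0,\cdot)<2\lambda t\}.$$
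Neither $E$ nor $F$ is contained in $\Omega_t$. Every non-empty sublevel or superlevel set of $u$ is connected and contains $E$ or $F$. So $u$ is monotone on $\Omega_t$.

Both $E$ and $F$ contain points at distance $t$ from $y_0$. By (AC), they are joined by a curve $\gamma\subseteq\{t/\lambda\le d(y_0,\cdot)\le\lambda t\}$. Cover $\gamma$ by at most $N_0$ balls $B(y,r)$ with $y\in\gamma$ and $r=t/(4\lambda L)$, where $N_0$ is independent of $t$. Since $u(\gamma)=[0,1]$, one of them satisfies $\omega(y,r)\ge1/N_0$. As $B(y,2Lr)\subseteq\Omega_t$, Theorem \ref{thm_slab} gives $\mathcal P_p(u;\Omega_t)\ge c$, where $c>0$ is independent of $E$, $F$, and $t$.

The sets $\Omega_t$ with $t=(4\lambda^2)^j\varepsilon$, $j\ge0$, are disjoint. By (\ref{eq_upper}), at most $C/c$ of these values of $t$ satisfy $t\le m/(4\lambda)$. This bounds $m/\varepsilon$.
\end{proof}

\begin{lemma}\label{lem_four}
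For any $T\ge1$, there is $T'$ with the following property. If $y,b,a,w\in Y$, $m:=d(y,b)\wedge d(a,w)>0$, and $d(y,a)\le Tm$, then
$$d(fy,fa)\wedge d(fy,fw)\le T'd(fy,fb).$$
\end{lemma}

\begin{proof}
Let $x=fy$, $R=d(fy,fb)$, and $K=2\lambda^2$. Suppose that $fa$ and $fw$ both lie outside $B(x,K^NR)$. It suffices to bound $N$.

Join $y$ to $a$ by a curve of diameter at most $\lambda Tm$. Choose points $z_0,\ldots,z_N$ on it with $d(x,fz_j)=K^jR$, and let $i<j$. By (LC), the points $x,fb,fz_i$ lie in a continuum inside $\overline B(x,\lambda K^iR)$. By the observation after Definition \ref{def_adm}, the points $fz_j,fa,fw$ lie in a continuum outside $B(x,K^jR/\lambda)$, hence outside $B(x,2\lambda K^iR)$.

The preimages of these two continua have diameter at least $m$. So Proposition \ref{prop_sep} gives $d(z_i,z_j)\ge\delta m$. The $N+1$ points $z_j$ lie in a set of diameter at most $\lambda Tm$, and the regularity of $Y$ bounds $N$.
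\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_reg}]
The spaces $X$ and $Y$ are path connected and doubling. By \cite[Theorem 10.19]{Hei01}, it suffices to find $C$ such that $0<d(y,a)\le d(y,b)$ implies $d(fy,fa)\le Cd(fy,fb)$.

Normalize $\diam X=4$. By uniform continuity, there is $c>0$ such that points of $Y$ whose images are at distance at least $1$ are themselves at distance at least $c$.

If $d(fy,fa)\ge1$, then $d(y,b)\ge c$. So $d(fy,fb)$ is bounded below by the uniform continuity of $f^{-1}$, and we are done. Otherwise, choose $w$ with $d(fy,fw)\ge2$. Then $d(fa,fw)\ge1$, so $d(a,w)\ge c$. Lemma \ref{lem_four}, with $T=1\vee(\diam Y/c)$, gives $d(fy,fa)\le T'd(fy,fb)$.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

For buildings, we need one more fact, which is proved in Section \ref{sec_building}.

\begin{proposition}\label{prop_building}
The gauge of $\partial\Gamma_{k,q}$ contains an admissible metric of dimension $Q>1$ that satisfies (B).
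\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\Phi:G\to H$ be an SBE. Then $H\in\mathfrak G$. Give $Y=\partial G$ an admissible metric in its gauge, of dimension $Q>1$, satisfying (A) in case (i) and (B) in case (ii). In case (i), we can arrange $Q>1$ by raising the metric to a power slightly less than $1$. Let $p>Q$ be given by Theorem \ref{thm_reg}.

By Proposition \ref{prop_bdy}(b), $\Cdim(\partial H)\le Q<p$. So the gauge of $\partial H$ contains a $D$-regular metric with $D<p$, and this metric is admissible. By Proposition \ref{prop_bdy}(a), $\partial\Phi$ has finite $p$-energy. It is therefore quasisymmetric by Theorem \ref{thm_reg}, and Proposition \ref{prop_bdy}(c) finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_class}]
(a) The building $I_{k,q}$ is quasi-isometric to $\Gamma_{k,q}$. By Theorem \ref{thm_main}, the given SBE is at sublinear distance from a quasi-isometry. By \cite{BP00,Xie06}, every quasi-isometry between two Bourdon buildings is at bounded distance from an isometry that preserves the cell structure. Such an isometry preserves $k$ and $q$.

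(b) The fundamental group of such a manifold is convex cocompact, and its limit set is a Sierpi\'nski carpet. In the spherical metric, which belongs to the gauge, this set is $D$-regular with $D<2$ \cite{Sul84}. So Theorem \ref{thm_main}(i) applies. By \cite{Fri06}, two such manifolds with quasi-isometric fundamental groups have a common finite cover. The converse is clear.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_carpet}]
The carpet is admissible of dimension $d_h<2$; see \cite{Mac10}. If $f$ is H\"older continuous with exponent $d_h/2$, then $\mathcal E_2(f,r)\le Cr^{-d_h}r^{d_h}=C$. By Theorem \ref{thm_reg}, $f$ is quasisymmetric. Every quasisymmetric self-homeomorphism of the carpet is an isometry by \cite{BM13}.
\end{proof}

\section{Proof of Proposition \ref{prop_building}}\label{sec_building}

Give $\Gamma=\Gamma_{k,q}$ the word metric for the generating set $\{s_i^a:a\not\equiv0\bmod q\}$, which is the gallery distance between chambers. Let $W=\Gamma_{k,2}$ be the reflection group of the right-angled $k$-gon, with generators $r_i$. Its exponential growth rate is $\tau=\arccosh\frac{k-2}2$.

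By \cite{Bou97,BP99}, $\partial\Gamma$ carries a metric $d$ with $d(\xi,\zeta)\asymp e^{-\tau(\xi|\zeta)}$ that is $Q$-regular, for $Q$ as in (\ref{eq_Q}), and supports a $(1,Q)$-Poincar\'e inequality. Such a space is quasiconvex (see \cite{HKST15}), so after a bi-Lipschitz change we may assume that $d$ is geodesic. Being a visual metric, $d$ is approximately self-similar and satisfies (LC) and (AC). It remains to construct a Lipschitz light function. We obtain it from the retraction onto an apartment.

\medskip
\emph{The retraction.} We use the normal form theorem for graph products \cite{Gre90}. A word $s_{i_1}^{a_1}\cdots s_{i_n}^{a_n}$ is geodesic if and only if no sequence of swaps of adjacent commuting letters brings two powers of the same generator together. Moreover, any two geodesic words for the same element differ by such swaps. This criterion involves neither $q$ nor the exponents. Hence, if the word is geodesic and represents $g$, then
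$$w(g):=r_{i_1}\cdots r_{i_n}\in W$$
is well defined, and $|w(g)|=|g|$.

The reflections $t_j=(r_{i_1}\cdots r_{i_{j-1}})r_{i_j}(r_{i_1}\cdots r_{i_{j-1}})^{-1}$, $1\le j\le n$, are distinct. Give $t_j$ the label $a_j\in\mathbb Z/q\mathbb Z$, and give all other reflections of $W$ the label $0$. Swaps do not change this labeling, so it depends only on $g$. Conversely, $g$ is determined by $w(g)$ and the labeling.

Let $g'=gs_i^a$. Either $g$ has a geodesic word ending in a power of $s_i$, or appending $s_i^a$ to a geodesic word for $g$ gives a geodesic word. In both cases, $w(g')\in\{w(g),w(g)r_i\}$, and the labelings of $g$ and $g'$ differ only at $w(g)r_iw(g)^{-1}$. Thus $w$ is $1$-Lipschitz, and for every finite $S\subseteq W$,
\begin{equation}\label{eq_path}
\text{an edge path in $w^{-1}(S)$ visits at most $\#S\cdot q^{k\#S}$ elements of $\Gamma$.}
\end{equation}

\medskip
\emph{The circle.} Replacing each $r_i$ by $s_i$ in geodesic words defines a $1$-Lipschitz right inverse of $w$, hence an isometric embedding $W\to\Gamma$. So $d$ induces a metric on $\partial W$ comparable to $e^{-\tau(\cdot|\cdot)}$. Since $\tau$ is the growth rate of $W$, this metric is $1$-regular \cite{Coo93}.

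As $W$ is a cocompact Fuchsian group, $\partial W$ is quasisymmetric to the round circle. So any two of its points bound an arc of diameter comparable to their distance. By $1$-regularity, the length of this arc is also comparable to their distance. Hence the arc length metric on $\partial W$ is comparable to $d$. Let $\pi_0:\partial W\to\mathbb R$ be the arc length distance to a fixed point.

The map $w$ sends geodesic rays from $1$ to geodesic rays and does not decrease Gromov products. So it induces a Lipschitz map $\partial w:\partial\Gamma\to\partial W$. Let $\pi=\pi_0\circ\partial w$.

\medskip
\emph{Lightness.} Let $\xi^0,\ldots,\xi^N\in\partial\Gamma$ be a sequence with steps at most $r$, whose image under $\pi$ has diameter at most $r$. We may assume that $r\le1$. Choose $n\ge0$ with $e^{-\tau n}\asymp r$.

The points $\partial w(\xi^j)$ lie in a union of two arcs of length at most $r$, and consecutive ones are within $Cr$ of each other. So they form a set of diameter at most $Cr$. Let $g_j$ be the $n$-th point of a geodesic ray from $1$ to $\xi^j$. By hyperbolicity, there is a constant $C_1$ such that, for all $j$,
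$$d(g_j,g_{j+1})\le C_1,\qquad d(w(g_j),w(g_0))\le C_1.$$
Join consecutive points $g_j$ by geodesics. The resulting edge path lies in $w^{-1}(S)$, where $S$ is the closed ball of radius $2C_1$ about $w(g_0)$. By (\ref{eq_path}), its diameter is bounded by a constant. Hence $(\xi^j|\xi^0)\ge n-C$, that is, $d(\xi^j,\xi^0)\le Cr$ for all $j$. So $\pi$ is Lipschitz light. \qed

\section*{AI statement}

The arguments and the text of this paper were produced by Claude, an AI model developed by Anthropic. They have not been checked by a human referee.

\end{document}
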